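\documentclass[notitlepage,leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\G}{\mathsf{G}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\vs}{\varsigma}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\avg}{\operatorname{avg}}
\title{\bf Beyond the Morse inequalities: stretched exponential multiplicity for the mean field equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We count the solutions of
$$(MF)\qquad -\Delta_g u=\varrho\Big(\frac{Ke^u}{\int_\Sigma Ke^u\,dV_g}-1\Big)$$
on a closed surface of area one when $\varrho$ is large. The known lower bounds come from the Betti numbers of the space of formal barycenters, whose sum is at most $\exp(C\ln^2\varrho)$. We prove that for every metric, every smooth positive $K$ and every large $\varrho$, the resonant values $\varrho\in8\pi\N$ included, there are at least $\exp(\varrho^{1/11})$ solutions whenever the solutions are non degenerate. This condition is generic. The Morse inequalities therefore account for a vanishing proportion of the solutions. A bound of the same size holds for the equilibria of $m$ identical point vortices.
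\end{abstract}

\noindent{\bf Key Words:} Mean field equation, Multiplicity, Morse theory, Point vortices.

\noindent{\bf AMS subject classification:} 35J61, 58J05, 58E05.

\section{Introduction and statement of the results}

Let $(\Sigma,g)$ be a closed, connected, oriented surface of area one and let $K$ be a smooth positive function on it. This paper is about the number of solutions of $(MF)$ with mean value zero. The equation governs statistical equilibria of point vortices and appears as a limit of self-dual Chern--Simons theory. On the round sphere, with $\varrho=8\pi$, it is Nirenberg's problem. Its solutions are the critical points of
$$J_\varrho(u)=\frac12\int_\Sigma|\nabla u|^2dV_g-\varrho\ln\int_\Sigma Ke^u\,dV_g$$
on the space $\mathring H^1(\Sigma)$ of $H^1$ functions with mean zero. A solution is \emph{non degenerate} if the Hessian of $J_\varrho$ is invertible there. What is known depends on $\varrho$.
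\begin{itemize}
\item In the \emph{non-resonant case} $8\pi m<\varrho<8\pi(m+1)$ the solutions form a compact set \cite{Li}. Chen and Lin \cite{CL1,CL2} computed their degree and Djadli \cite{Dj} proved that one exists. Malchiodi \cite{Ma} and De Marchis \cite{DeM} bounded their number from below, for generic data, by the sum of the reduced Betti numbers of the space $B_m(\Sigma)$ of formal barycenters of order $m$.
\item In the \emph{resonant case} $\varrho=8\pi m$, Ahmedou, Ben Ayed and Lucia \cite{ABL} identified the critical points at infinity. Ahmedou and Ben Ayed \cite{AB} proved Morse inequalities relating these, the solutions and the Betti numbers of $B_{m-1}(\Sigma)$; see \cite{AHWZ} for surfaces with boundary. For large $m$ there are no critical points at infinity, and the bound is again a sum of Betti numbers.
\end{itemize}
These bounds grow slowly. The strata of $B_m(\Sigma)$ are open simplex bundles over the spaces of unordered configurations of $l\le m$ points. By \cite{BCT}, the total mod $2$ Betti number of such a space is the coefficient of $x^l$ in $(1+x)(1-x)^{\chi(\Sigma)-2}\prod_{i\ge0}(1-x^{2^i})^{-1}$. Hence the total Betti number of $B_m(\Sigma)$ is at most $\exp(C\ln^2m)$. We know of no larger lower bound for general data. Our main result shows that the true number of solutions is of a different order.

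\begin{thm}\label{t1}
There is $\varrho_0$, depending only on $(\Sigma,g)$ and on a bound for $\|\ln K\|_{C^3}$, with the following property. If $\varrho\ge\varrho_0$, resonant or not, and all solutions of $(MF)$ are non degenerate, then $(MF)$ has at least
$$\exp(\varrho^{1/11})$$
solutions, all with the same Morse index.
\end{thm}

\begin{rem}\rm
With $v=u+\ln K$ the equation reads $-\Delta_gv-\varrho(e^v/\int e^v-1)=-\Delta_g\ln K$. Non degeneracy says that the right side is a regular value of a Fredholm map of index zero. By the Sard--Smale theorem it holds, for any given $g$ and $\varrho$, for a residual set of $K$. In particular, for every metric and a residual set of $K$, the conclusion holds at all large resonant values at once.
\end{rem}

Theorem \ref{t1} follows from a statement on the sublevel sets $J_\varrho^a=\{J_\varrho<a\}$ which needs no genericity.

\begin{thm}\label{t2}
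Let $m$ be large, depending only on $(\Sigma,g)$ and on a bound for $\|\ln K\|_{C^3}$, and let $8\pi m<\varrho<8\pi(m+1)$. There are $q\in\N$, $a\in\R$ and $\tau>0$ such that
$$\dim H_q\big(J_\varrho^{a+\theta},J_\varrho^{a-\theta};\Z_2\big)\ge\exp(m^{0.094})\qquad\text{for all }\theta\in[\tau,2\tau].$$
\end{thm}

Let $G$ be the Green function of $-\Delta_g$ with mean zero and $H(a,a)=\lim_{x\to a}\big(G(a,x)+\frac1{2\pi}\ln d_g(a,x)\big)$. The reduced energy of \cite{CL2,AB} is
\begin{equation}\label{red}
\F^K_m(a_1,\dots,a_m)=8\pi\sum_{i<l}G(a_i,a_l)+\sum_i\phi(a_i),\qquad\phi(a)=\ln K(a)+4\pi H(a,a).
\end{equation}
Its critical points are the possible blow-up sets for $(MF)$. They are also the equilibria of $m$ identical point vortices in an external field; see \cite{ABF} for existence results.

\begin{thm}\label{t3}
If $m$ is large and $\F_m^K$ is a Morse function, then it has at least $\exp(m^{1/11})$ critical points which do not differ by a permutation.
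\end{thm}

The exponent $1/11$ is what our estimates give and we do not claim that it is optimal. We do not know whether the growth is exponential in $\varrho$.

The homology classes of Theorem \ref{t2} are carried by \emph{rings}. Put $k$ vortices on a circle in the middle of an otherwise empty disc of area $k/m$. Such a ring is neutral, so many rings can float among the remaining vortices. We use about $m^{0.095}$ rings with about $m^{0.7}$ vortices each. The sizes of the rings are almost free, which gives a stretched exponential number of choices. To each choice we attach a cycle and a dual cocycle of a pair of sublevel sets. One ring is larger than the others and absorbs the excess mass $\varrho-8\pi m$. On it the bubbles are allowed to melt into a vortex sheet, along a family parametrized by Blaschke products.

Several tools are borrowed. The splitting of the Coulomb energy and the smearing of charges follow \cite{SS,RS}. Moving a single point of a minimizer to control its potential is an idea of \cite{RNS,LRY}. The spectrum of a vortex polygon goes back to Thomson and Havelock \cite{Ha}. The passage from a row of vortices to a sheet is modelled on Stuart's solutions \cite{St}, and solutions of Liouville equations concentrating on a curve were built in \cite{KPV}. Lemma \ref{A1} was suggested by identities for orthogonal polynomials on the circle \cite{KN}.

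Section 2 fixes the notation. Sections 3 and 4 study the reduced energy near ring configurations. Sections 5 and 6 bound the functional from above and from below. The theorems are proved in Section 7, and the appendix contains two inequalities in the plane.

\section{Notation and definitions}

We write $\varrho=8\pi(m+\e)$ with $0<\e<1$ and take $m$ large. Constants $C$ depend only on $(\Sigma,g)$ and $\|\ln K\|_{C^3}$. The symbol $o(\cdot)$ refers to $m\to\infty$ and is uniform in all other parameters, including $\e$. We set
\begin{gather*}
n=\lfloor m^{0.7}\rfloor,\quad N=\lfloor m^{0.095}\rfloor,\quad M=m\ln m,\quad R=\sqrt{n/(\pi m)},\\
\kappa=m^{0.51},\quad\vs=m^{-10},\quad h_*=2\ln2-1>0.38,\quad T=3h_*n .
\end{gather*}
With $\|u\|=\|\nabla u\|_{L^2}$, we work with
$$I(u)=\frac{\|u\|^2}{16\pi}+(m+\e)\Big(\int u\,dV_g-\ln\frac{\int Ke^u\,dV_g}{m+\e}\Big)+m(1+\ln\pi).$$
It is invariant under adding constants to $u$, and equals $J_\varrho/8\pi$ plus a constant on $\mathring H^1$.

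\medskip\noindent{\bf Coordinates.}
For $c\in\Sigma$ choose a holomorphic coordinate $z_c$ centered at $c$ in which $dV_g=(1-\frac12K_g(c)|z|^2+O(|z|^3))\,dA$, where $K_g$ is the Gauss curvature. It is obtained by composing a uniformizing chart with a cubic polynomial, and it depends smoothly on $c$ up to rotation. Let $\A_c(s)=m\,{\rm Vol}_g\{|z_c|<s\}$ and $\beta=K_g/4\pi$. Then
\begin{equation}\label{ds}
\frac{ds}s=\frac12\Big(\frac1\A+\frac{\beta(c)}m+O\Big(\frac{\A}{m^2}\Big)\Big)d\A .
\end{equation}

\noindent{\bf Potentials.}
Put $\G=8\pi G\ge-C$, $U_\mu=\int\G(\cdot,x)\,d\mu(x)$ and $\la\mu,\nu\ra=\int U_\mu\,d\nu$, so that $\la\mu,\mu\ra=\|U_\mu\|^2/8\pi$. A finite set $A$ is identified with its counting measure, and $\F(A)$ is given by \eqref{red}. For $a\in A$ let $V_a=U_{A\setminus a}(a)$. Moving $a$ to $x$ changes $\F$ by $U_{A\setminus a}(x)-V_a+O(1)$.

Let $\delta_a^\vs$ be the uniform probability on $\{|z_a|=\vs\}$ and $A^\vs=\sum_{a\in A}\delta_a^\vs$. The kernel $\G^\vs(a,x)=\la\delta_a^\vs,\delta_x^\vs\ra$ satisfies
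\begin{equation}\label{smear}
-C\le\G^\vs\le C\ln m,\qquad\G^\vs\le\G+C\vs^2,\qquad|\G^\vs-\G|\le C\vs^2\ \text{ if }d_g\ge3\vs .
\end{equation}
We write $\tilde U_A=\sum_{a\in A}\G^\vs(a,\cdot)$.

\medskip\noindent{\bf Rings.}
A \emph{ring} is a triple $(k,c,r)$, where $k\in[n,4n]$ is an integer and $\alpha:=\A_c(r)\in[0.49k,0.51k]$. Its coordinate is $\zeta=z_c/r$ and its \emph{circle} is $\Gamma=\{|\zeta|=1\}$, with uniform probability $\sigma$. Its \emph{core} is $\{|\zeta|<1.1\}$ and its \emph{hole} is $D=\{|z_c|<\bar r\}$, where $\A_c(\bar r)=k$. On the hole
\begin{equation}\label{reg}
\G=-4\ln|\zeta-\zeta'|+\mathsf R(\zeta,\zeta'),\qquad\mathsf R(\zeta,\zeta)=8\pi H-4\ln r+O(R^2),
\end{equation}
and all derivatives of $\mathsf R$ of positive order are $O(R)$.

The \emph{profile} of the ring is the function $w$ of $s=|z_c|$ which vanishes outside $D$ and satisfies $s\,w'(s)=4(\A_c(s)-k{\bf 1}_{s>r})$ inside. Thus $-\Delta_g w=8\pi(k\sigma-\bar m)$, where $\bar m$ is the rotation average of $m{\bf 1}_D\,dV_g$. The densities of these last two measures differ by $O(mR^3)$. Between $\Gamma$ and $\partial D$, $w$ is nonnegative and comparable to $m\,{\rm dist}(\cdot,\partial D)^2$. By \eqref{ds},
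\begin{align}
e&:=\frac{\|w\|^2}{16\pi}=\int_0^k(\A-k{\bf1}_{\A>\alpha})^2\Big(\frac1\A+\frac{\beta(c)}m\Big)d\A+O\Big(\frac{n^4}{m^2}\Big),\label{e}\\
w(\Gamma)&=h_*k+\frac{\beta(c)k^2}{4m}+O\Big(|\alpha-k/2|+\frac{n^3}{m^2}\Big).\label{height}
\end{align}
The integral in \eqref{e} equals $h_*k^2/2+\beta(c)k^3/(12m)$ when $\alpha=k/2$, and exceeds this value by at least $C^{-1}(\alpha-k/2)^2$ in general. We put
$$e_*(k)=\frac{h_*k^2}2+\frac{k^3}{12m}\min_\Sigma\beta .$$

An integer vector $k=(k_0,\dots,k_N)$ is \emph{admissible} if $|k_0-3n|\le n/\sqrt N$ and $n\le k_j\le2n$ for $j\ge1$. A \emph{system} of type $k$ consists of rings $(k_j,c_j,r_j)$, $0\le j\le N$, whose \emph{overlaps} $\bar r_i+\bar r_j-d_g(c_i,c_j)$, $i\ne j$, are at most $R/100$. Then $D_i$ does not meet $\{|\zeta_j|\le1.3\}$. The profile of the system is $w=\sum_jw_j$.

An element of $W_k$ is a system of type $k$ together with a set $A$ of $m$ distinct points. It has a subset $\nu_j$ of $k_j$ points on each $\Gamma_j$, and its other points, called \emph{free}, lie outside all the cores. Rings and points are unlabelled. Since $\F\to+\infty$ at collisions,
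$$E(k)=\min_{W_k}\F$$
is attained.

\section{The reduced energy on ring configurations}

\begin{lem}\label{split}
For every system and every set $A$ of $m$ points,
\begin{gather}
\frac{\|U_{A^\vs}-w\|^2}{16\pi}+\sum_je_j+\sum_{i<j}\int w_i\,d\bar m_j+\Big(\sum_{a\in A}w(a)-\sum_jk_jw_j(\Gamma_j)\Big)\le\F(A)+CM,\label{s1}\\
\sup|\tilde U_A-w|\le C\sqrt{\ln m}\,\|U_{A^\vs}-w\|+C\sqrt M.\label{s2}
\end{gather}
\end{lem}

\begin{proof}
By \eqref{smear}, $\frac12\la A^\vs,A^\vs\ra\le\F(A)+CM$. On the other hand
$$\tfrac12\la A^\vs,A^\vs\ra=\frac{\|U_{A^\vs}-w\|^2}{16\pi}+\int w\,dA^\vs-m\int w\,dV_g-\frac{\|w\|^2}{16\pi}.$$
We have $\int w\,dA^\vs=\sum_aw(a)+o(1)$. Since $w_j$ is radial, $k_jw_j(\Gamma_j)-m\int w_j=2e_j$. For $i\neq j$, $\frac1{8\pi}\int\nabla w_i\cdot\nabla w_j=-\int w_i\,d\bar m_j$. This gives \eqref{s1}. For \eqref{s2}, test $U_{A^\vs}-w$ against $\delta_x^\vs$ and use $\la\delta^\vs_x,\delta_x^\vs\ra\le C\ln m$ and $|\int w|\le CNn^2/m\le C\sqrt M$.
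\end{proof}

\begin{pro}\label{weak}
For admissible $k$ we have $|E(k)-\sum_je_*(k_j)|\le CM$. Let $A\in W_k$ and $\F(A)=E(k)+\theta$ with $\theta\le n/100$. Then:
\begin{enumerate}
\item[\rm(i)] $\|U_{A^\vs}-w\|^2\le CM$, $\ |\tilde U_A-w|\le\kappa$, $\ |\alpha_j-k_j/2|\le C\sqrt M$, and all overlaps are at most $m^{-0.09}R$;
\item[\rm(ii)] $\G(a,a')\le\theta+4\kappa$ for distinct $a,a'\in A$, and no free point lies in $\{|\zeta_j|\le1.2\}$;
\item[\rm(iii)] $V_a\le\frac23T+\theta+o(n)$ for $a\in A\setminus\nu_0$.
\end{enumerate}
\end{pro}

\begin{proof}
On $W_k$ the third and fourth terms of \eqref{s1} are nonnegative. With \eqref{e} this gives $E(k)\ge\sum e_*(k_j)-CM$.

For the upper bound take disjoint holes with $\alpha_j=k_j/2$, within distance $C\sqrt NR$ of a minimum point of $\beta$. Then $\sum e_j\le\sum e_*(k_j)+CN^2n^4/m^2$, and the last term is at most $CM$. Choose the points independently, $k_j$ of them with law $\sigma_j$ and the others uniformly outside the holes. The expectation of $\F$ is at most $\frac12\la\mu,\mu\ra+Cm$, where
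$$\mu=\sum_j(k_j\sigma_j-\bar m_j)+\mu',\qquad\mu'=\sum_j(\bar m_j-m{\bf1}_{D_j}dV_g).$$
Here $\int w\,d\mu'=0$, and $\la\mu',\mu'\ra\le CN(nR^3)^2\le M$ by Poincar\'e's inequality on each hole. So $E(k)\le\sum e_*(k_j)+CM$.

An overlap $s>m^{-0.09}R$ would contribute at least $C^{-1}n^2(s/R)^4\gg M$ to the third term of \eqref{s1}. Thus (i) follows from \eqref{s1}, \eqref{s2} and \eqref{e}.

Let $w^*=0$ if $a$ is free and $w^*=w_j(\Gamma_j)$ if $a\in\nu_j$. Within $W_k$ we can move $a$ to a point where $w=w^*$ and which is at distance at least $3\vs$ from $A$. Hence $V_a\le w^*+\theta+2\kappa$, which gives (iii). By \eqref{smear} and (i), $V_a-\G(a,a')\ge w(a)-2\kappa$. Therefore
$$\G(a,a')+w(a)-w^*\le\theta+4\kappa .$$
As $w(a)\ge w^*$, and $w_j\ge0.09n$ on $\{1\le|\zeta_j|\le1.2\}$, we get (ii).
\end{proof}

Let $A$ be as in Proposition \ref{weak}. On $\{|\zeta_j|\le1.2\}$ write
$$U_A=Q_j-4\sum_{a\in\nu_j}\ln|\zeta_j-\zeta_j(a)|,\qquad Q_j=\bar Q_j+v_j,$$
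where $Q_j$ is smooth, $\Delta_gQ_j=8\pi m$, and $\bar Q_j(s)$ is its mean on $\{|\zeta_j|=s\}$. Then $s\bar Q_j'(s)=4\A_{c_j}(r_js)$. The function $h_j=U_A-w_j$ has the same mean $\bar h_j$ on all the circles $\{|\zeta_j|=s\}$, $1\le s\le1.2$, and $|\bar h_j|\le 2\kappa$. We measure the disturbance felt by ring $j$ by
$$\omega_j=\frac Mn+\sup_{1\le s\le1.15}\frac1{2\pi}\int_0^{2\pi}|h_j(se^{i\theta})-\bar h_j|\,d\theta .$$

\begin{lem}\label{local}
We have $\omega_j\le C\sqrt M$ and, with norms taken in the coordinate $\zeta_j$,
$$\|v_j\|_{C^4(|\zeta_j|\le1.1)}\le C\omega_j,\qquad\Big|\int\chi\,d(\nu_j-k_j\sigma_j)\Big|\le C\omega_j\|\chi\|_{C^3}\quad\text{for all }\chi.$$
\end{lem}

\begin{proof}
The first bound follows from Proposition \ref{weak}(i) and the trace inequality, since $U_A-U_{A^\vs}$ is $o(1)$ in $L^1$ of each circle. Up to a term which is $O(nR^3)=O(M/n)$ in $C^4$, $v_j$ is a harmonic function ${\rm Re}\sum_{l\ge1}b_l\zeta^l$. With $p_l=\sum_{a\in\nu_j}\zeta(a)^l$ we have, for $|\zeta|\ge1$,
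$$h_j-\bar h_j=v_j+4\,{\rm Re}\sum_{l\ge1}p_l\zeta^{-l}/l .$$
The Fourier coefficients on the circles $s=1$ and $s=1.15$ give $|b_l|\le C\omega_j1.15^{-l}$ and $|p_l|\le Cl\omega_j$. Both estimates follow.
\end{proof}

We need much smaller $\omega_j$. The rings of a minimizer might press against each other, and we avoid this by choosing their sizes well.

\begin{pro}\label{fine}
There is a set $\mathcal K$ of at least $e^{N/8}$ admissible vectors, no two of which differ by a permutation, such that for $k\in\mathcal K$ every minimizer of $\F$ on $W_k$ satisfies $\sum_j\omega_j^2=o(n)$.
\end{pro}

\begin{proof}
Let $\mathcal D(k)=E(k)-\sum e_*(k_j)$. Let $k^{(j)}$ be $k$ with $k_j$ lowered by one, assumed admissible, and put $\partial_j\mathcal D=\mathcal D(k)-\mathcal D(k^{(j)})$. We claim that every minimizer $A$ satisfies
\begin{equation}\label{claim}
\omega_j\le2(\partial_j\mathcal D)_++CM/n .
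\end{equation}
By Lemma \ref{local}, the integrals of $v_j$ and of its radial derivative against $\nu_j$ are $O(M)$. Dilating $\nu_j$ with its circle is allowed, so the derivative of $\F$ in this direction vanishes:
$$-2k_j(k_j-1)+4k_j\alpha_j+O(M)=0 .$$
So $\alpha_j=k_j/2+O(M/n)$, and \eqref{height} gives
\begin{equation}\label{f1}
w_j(\Gamma_j)\ge e_*(k_j)-e_*(k_j-1)-CM/n .
\end{equation}
For $k_j$ points of the unit circle, the product of all $|\zeta-\zeta'|$ over ordered pairs is at most $k_j^{k_j}$, with equality for the regular polygon. So the mean of $V_a$ over $\nu_j$ is at least $\bar Q_j(1)-CM/n$, and some $a\in\nu_j$ has
\begin{equation}\label{f2}
V_a\ge\bar h_j+w_j(\Gamma_j)-CM/n .
\end{equation}
Moving $a$ along $\Gamma_j$ cannot lower $\F$. Hence $U_A\ge V_a-C$, and so $h_j\ge\bar h_j-CM/n$, on $\Gamma_j$.

Let $V_*$ be the minimum of $U_A$ outside the cores. Moving $a$ to a minimum point gives an element of $W_{k^{(j)}}$, so $E(k^{(j)})\le E(k)-V_a+V_*+C$. With \eqref{f1} and \eqref{f2} we obtain
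$$h_j\ge V_*\ge\bar h_j-\partial_j\mathcal D-CM/n\qquad\text{on }\partial D_j .$$
Between $\Gamma_j$ and $\partial D_j$ we have $-\Delta_gh_j\ge-CmR^3$. The minimum principle gives $h_j\ge\bar h_j-(\partial_j\mathcal D)_+-CM/n$ there. Since $\bar h_j$ is the mean on each circle in the definition of $\omega_j$, \eqref{claim} follows.

By a greedy choice and Hoeffding's bound there are $e^{N/8}$ words $s\in\{0,1\}^N$ at mutual Hamming distances at least $N/4$. For each of them put
$$\bar k_0=3n,\qquad\bar k_j=\lfloor5n/4\rfloor+(2j+s_j)\lfloor n/(5N)\rfloor\quad(1\le j\le N).$$
Let $\Delta=n/(30\sqrt N)$. The vectors $\bar k$ are more than $2\Delta$ apart in the Euclidean norm. Let $k$ minimize $\mathcal D(k)+C_1M|k-\bar k|^2/\Delta^2$ among integer vectors with $|k-\bar k|\le\Delta$. Since $|\mathcal D|\le CM$, a large constant $C_1$ forces $|k-\bar k|\le\Delta/2$. Then $\partial_j\mathcal D\le C_1M(2|k_j-\bar k_j|+1)/\Delta^2$, and by \eqref{claim}
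$$\sum_j\omega_j^2\le CNM^2/n^2\le Cm^{0.695}\ln^2m=o(n).$$
Sorting does not increase Euclidean distances and $(\bar k_1,\dots,\bar k_N)$ is increasing. So different words give vectors $k$ which differ even after a permutation.
\end{proof}

\section{The unstable directions of the reduced energy}

Fix $k\in\mathcal K$ and a minimizer $A\in W_k$, with its system of rings. Let $\theta_{jl}=2\pi l/k_j$. We consider real vectors $y=(y_{jl})$, $0\le j\le N$, $1\le l\le k_j$, such that each $y^j=(y_{jl})_l$ is orthogonal to $1$, $\cos\theta_{jl}$ and $\sin\theta_{jl}$. Put
$$|y^j|^2=k_j\sum_ly_{jl}^2,\qquad|y|^2=\sum_j|y^j|^2,\qquad Y_k=\{y:|y|^2\le t^2n\}.$$
Here $t\le1/100$ is an absolute constant fixed below. The ball $Y_k$ has dimension $\sum_j(k_j-3)$, and $|y_{jl}|\le t$ on it.

\begin{pro}\label{Z}
There is a continuous family $Z_k(y)=(Z_1,\dots,Z_m)$, $y\in Y_k$, such that:
\begin{enumerate}
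\item[\rm(a)] the points of $Z_k(y)$ in $\{|\zeta_j|\le1.2\}$ are exactly the points $\zeta_j=\exp(y_{jl}+i\theta_{jl})$;
\item[\rm(b)] mutual distances are at least $\exp(-m^{0.4})$, and a disc of radius $3\vs$ contains at most $m^{0.1}$ points;
\item[\rm(c)] $\F(Z_k(y))\le E(k)-\frac13|y|^2+o(n)$;
\item[\rm(d)] $\sup|\tilde U_{Z_k(y)}-w|=o(n)$.
\end{enumerate}
\end{pro}

\begin{proof}
Let $\nu_j(y)$ be the set of points in (a), $\gamma_j=\nu_j(y)-\nu_j$ and $b_j=\omega_j+|y^j|$. By Proposition \ref{fine}, $\sum b_j^2\le Cn$ and $\sum\omega_jb_j=o(n)$. By Lemma \ref{local},
\begin{equation}\label{gam}
\Big|\int\chi\,d\gamma_j\Big|\le Cb_j\|\chi\|_{C^3}.
\end{equation}
Let $D_j'$ be $D_j$ with its radius multiplied by $1-m^{-0.08}$. These discs have disjoint closures. Their exterior $O$ is connected, and $0\le w\le Cnm^{-0.16}$ on $O$. Let $\hat\gamma_j$ be the balayage of $\gamma_j$ onto $\partial D_j'$. It has mass zero and angular density $O(b_j)$, and $U_{\gamma_j}-U_{\hat\gamma_j}$ is constant outside $D_j'$.

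\medskip\noindent{\bf Step 1: one ring.}
Let $\Delta_j$ be the change of $\F$ when only $\nu_j$ is replaced by $\nu_j(y)$. We claim that
\begin{equation}\label{one}
\Delta_j-\tfrac12\la\hat\gamma_j,\hat\gamma_j\ra\le-\tfrac13|y^j|^2+C\omega_jb_j+o(b_j^2).
\end{equation}
We drop the index $j$ and write $y_l=\sum_p\hat y_pe^{ip\theta_l}$ with $2\le|p|\le k/2$, so that $|y|^2=k^2\sum|\hat y_p|^2$. By \eqref{reg}, \eqref{gam} and Lemma \ref{local}, $\Delta$ is the change of $-2\sum_{\zeta\ne\zeta'}\ln|\zeta-\zeta'|$ plus $\int\bar Q\,d\gamma$, up to $O(\omega b+Rb^2)$.

Since $\sum y_l=0$ and $\alpha=k/2+o(n)$, Taylor's formula gives $\int\bar Q\,d\gamma\le(2e^{2t}+o(1))|y|^2$.

Replacing $\nu$ by the regular polygon does not increase the logarithmic sum. Passing from the polygon to $\nu(y)$ changes it by
$$-\sum_{l\ne l'}\ln\Big(1+\frac{\sinh^2\frac{y_l-y_{l'}}2}{\sin^2\frac{\theta_l-\theta_{l'}}2}\Big)\le-\sum_{l,l'}\frac{(y_l-y_{l'})^2/4}{\sin^2\frac{\theta_l-\theta_{l'}}2+t^2}=-k^2\sum_p(\vartheta_{|p|}+o(1))|\hat y_p|^2,$$
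where we used $\ln(1+x)\ge x/(1+x)$ and
$$\vartheta_p=\frac1{2\pi}\int_0^{2\pi}\frac{\sin^2(p\theta/2)}{\sin^2(\theta/2)+t^2}\,d\theta=\frac{1-(\sqrt{1+t^2}-t)^{2p}}{2t\sqrt{1+t^2}} .$$
This increases with $p$ and tends to $p$ as $t\to0$. Fix $t$ so that $\vartheta_2\ge1.96$, $\vartheta_3\ge2.9$ and $2e^{2t}\le2.04$.

This handles the modes $|p|\ge3$. For $|p|=2$ we use the second term on the left of \eqref{one}. The moment $\int\zeta^2d\hat\gamma=\int\zeta^2d\gamma$ equals $2k\hat y_{-2}+O(\omega)$, and $\partial D'$ has radius $\sqrt2+o(1)$ in the coordinate $\zeta$. Expanding the logarithmic kernel in Fourier series on $\partial D'$, we find
$$\tfrac12\la\hat\gamma,\hat\gamma\ra\ge\tfrac14\Big|\int\zeta^2d\hat\gamma\Big|^2-o(b^2)\ge\tfrac12k^2(|\hat y_2|^2+|\hat y_{-2}|^2)-C\omega b-o(b^2).$$
Since $2.04-1.96-0.5<-\frac13$, \eqref{one} follows.

\medskip\noindent{\bf Step 2: screening by the free points.}
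Let $a,a'$ be free points and let $V_*$ be as in Proposition \ref{fine}. Minimality gives $V_a\le V_*+C$. The mean of $U_A$ on $\{|z_a|=m^{-1/2}\}$ is at least $V_*$. It is at most $V_a+2\ln m+C-4\ln_+\big(m^{-1/2}/d_g(a,a')\big)$. Therefore
$$d_g(a,a')\ge C^{-1}/m,\qquad|V_a-V_*|\le C\ln m .$$
A \emph{transfer} moves a free point, its source, to a target at distance $m^{-3}$ from another free point. At the target, $U_A\le V_*+C\ln m$. Suppose we perform $\ell$ transfers in which all the free points involved are distinct, and let $\tau$ be the resulting change of the measure $A$. Then $\F$ increases by at most
\begin{equation}\label{tr}
\tfrac12\la\tau^\vs,\tau^\vs\ra+C\ell\ln m .
\end{equation}

Let $L=\lceil\ln^2m\rceil$. Cut $\partial D'_j$ into equal arcs $I_{j1},\dots,I_{jL}$ and put $q_{jp}=\hat\gamma_j(I_{jp})=O(b_j/L)$. The holes are almost round, have comparable radii and overlap by at most $m^{-0.09}R$. So within distance $CR/L$ of each arc there is a disc $S_{jp}$ of radius $C^{-1}R/L^2$ lying outside all the holes. Testing $U_{A^\vs}-w$ against a bump function shows that the concentric disc of half the radius contains at least $C^{-1}n/L^4$ free points. Hence for every $(j,p,p')$ we can fix a list of $\lceil n^{0.6}\rceil$ transfers from $S_{jp}$ to $S_{jp'}$, all the free points involved in all the lists being distinct. Put
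$$s_{jpp'}(y)=\frac{(q_{jp})_+(q_{jp'})_-}{\sum_{p''}(q_{jp''})_+},$$
with value $0$ if the denominator vanishes. These functions are continuous and their sum is at most $C\sum b_j\le C\sqrt{Nn}$.

Let $Z^\flat$ be obtained from $A$ by replacing each $\nu_j$ by $\nu_j(y)$ and performing the first $\lfloor s_{jpp'}\rfloor$ transfers of each list. Put $\hat\gamma=\sum\hat\gamma_j$. All the mixed terms $\la\gamma_i,\gamma_j\ra$ and $\la\gamma_j,\tau\ra$ are unchanged by balayage and smearing. So by \eqref{tr},
$$\F(Z^\flat)-\F(A)\le\sum_j\big(\Delta_j-\tfrac12\la\hat\gamma_j,\hat\gamma_j\ra\big)+\tfrac12\la\hat\gamma+\tau^\vs,\hat\gamma+\tau^\vs\ra+o(n).$$
The lists of ring $j$ bring the net mass $-q_{jp}+O(L)$ to $S_{jp}$. Thus, up to smeared point masses of total variation $O(NL^2)$, the measure $\hat\gamma+\tau^\vs$ is a sum over $(j,p)$ of measures of mass zero and total variation $O(b_j/L+L)$. They are carried by discs of radius $CR/L$ whose doubles have bounded overlap. By Poincar\'e's inequality, the integral of a function against such a piece is at most $C(b_j/L+L)\sqrt{\ln m}$ times the Dirichlet norm of the function on the doubled disc. Therefore
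$$\la\hat\gamma+\tau^\vs,\hat\gamma+\tau^\vs\ra\le C\frac{\ln m}L\sum_jb_j^2+CN^2L^4\ln m=o(n).$$
With \eqref{one}, this proves (c) for $Z^\flat$.

\medskip\noindent{\bf Step 3: a continuous family.}
Call \emph{sites} the free points and the targets. Their mutual distances are at least $m^{-4}$. For each transfer, join source and target by an arc in $O$ having a tubular neighbourhood in $O$, of width $m^{-C}$, which contains no other site. Rescaling the tube to a square, we get an isotopy which is supported in the tube, carries the source to the target, and has bi-Lipschitz constants at most $m^C$.

For a list and $s\ge0$, compose the final maps of its first $\lfloor s\rfloor$ isotopies with the next isotopy at time $s-\lfloor s\rfloor$. Take $s=s_{jpp'}(y)$, compose these homeomorphisms over all lists in a fixed order, and apply the result to the free points of $A$. Together with the $\nu_j(y)$ this defines $Z_k(y)$. It is continuous and satisfies (a). It differs from $Z^\flat$ by at most one point for each list, and these points lie in $O$. At most $C\sqrt{Nn}\le Cm^{0.3975}$ maps have been composed, which gives (b).

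On $O$ we have $|\tilde U_{Z^\flat}-\tilde U_A|\le C\sqrt{Nn}\ln m\le\kappa$. Using \eqref{smear} and (b), we obtain
$$\F(Z_k(y))-\F(Z^\flat)\le CNL^2(nm^{-0.16}+\kappa)+C(NL^2)^2m^{0.4}=o(n).$$
This proves (c). Finally, for $Z_k(y)$ the fourth term of \eqref{s1} is at least $-Cn\sum|y_{jl}|\ge-Cn\sqrt{Nn}$. So (c) and \eqref{s1} give $\|U_{Z_k(y)^\vs}-w\|^2\le m^{1.1}$, and (d) follows from \eqref{s2}.
\end{proof}

From now on $\delta=t^2/4$.

\section{Test functions and the expansion of the functional}

Let $\mu_{a,\lambda}$ be the probability measure proportional to $(1+\lambda^2|z_a|^2)^{-2}dA$ on a coordinate disc of fixed size, and $\varphi_{a,\lambda}=U_{\mu_{a,\lambda}}$. The usual computations, as in the appendix of \cite{AB}, give
\begin{gather*}
\varphi_{a,\lambda}=\G(a,\cdot)-2\ln\big(1+\lambda^{-2}|z_a|^{-2}\big)+O(1/\lambda),\qquad|\nabla\varphi_{a,\lambda}|\le\frac C{d_g(a,\cdot)+1/\lambda},\\
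\la\mu_{a,\lambda},\mu_{a,\lambda}\ra=4\ln\lambda+8\pi H(a,a)-2+O(1/\lambda),
\end{gather*}
where the logarithm in the first formula is omitted outside the disc.

Let $k\in\mathcal K$, $\zeta=\zeta_0$ and $\lambda_*=e^{n/10}$. A point $p$ of the parameter space $\mathcal P_k$ is an element of $W_k$, with strict inequalities in its definition, modified in two ways:
\begin{itemize}
\item the points of $\Gamma_0$ are replaced by $k_0$ unordered, possibly equal, points of $\{|\zeta|<1\}$, the zeros of a monic polynomial $P(\zeta)$;
\item each of the other points $a_i$ carries a number $\lambda_i>\lambda_*$.
\end{itemize}
Thus $\mathcal P_k$ is a manifold of dimension $3m-\dim Y_k$.

Let $P^*(\zeta)=\zeta^{k_0}\overline{P(1/\bar\zeta)}$ and $f=P/P^*$. For $|\xi|=1$ the fibre $\nu_\xi=f^{-1}(\xi)$ consists of $k_0$ distinct points of $\Gamma_0$. Together with the $a_i$ it forms an element $A_\xi$ of $W_k$. The average of $\nu_\xi$ over $\xi$ is $\sigma_P=|f'|\,d\theta/2\pi$, and
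$$\int\ln|\zeta-\zeta'|\,d\sigma_P(\zeta')=\ln\max(|P(\zeta)|,|P^*(\zeta)|).$$
The fibres interlace, so $|\int\chi\,d(\nu_\xi-\sigma_P)|\le C\|\chi'\|_\infty$ for functions $\chi$ on the circle. Let $\chi_0(|\zeta|)$ be a fixed cut-off function, equal to $1$ for $|\zeta|\le1.05$ and supported in the core. We define
\begin{gather*}
u_p=\sum_i\varphi_{a_i,\lambda_i}+U_{\sigma_P}+\chi_0\psi,\qquad\psi=-2\ln\big(1+\min(|f|,|f|^{-1})^2\big),\\
\Lambda=\ln\int Ke^{u_p}dV_g,\qquad\Theta(p)=\min_\xi\F(A_\xi)-E(k)+\e(\Lambda-T)_+ .
\end{gather*}
These do not depend on the rotation of $\zeta$, and they are continuous in $p$. Put
$$\mathcal O_k=\{\Theta<\delta n\},\qquad\mathcal C_k=\{\Theta\le\delta n/2,\ \lambda_i\ge2\lambda_*\text{ for all }i\}.$$

\begin{pro}\label{upper}
The set $\mathcal C_k$ is compact, and
\begin{align*}
I(u_p)&\le-E(k)-\e T+o(n)&&\text{on }\mathcal O_k,\\
I(u_p)&\le-E(k)-\e T-\delta n/2+o(n)&&\text{on }\mathcal O_k\setminus\mathcal C_k .
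\end{align*}
\end{pro}

\begin{proof}
Let $p\in\mathcal O_k$. Proposition \ref{weak} and Lemma \ref{local} apply to a fibre minimizing $\F(A_\xi)$. In particular the $a_i$ lie outside $\{|\zeta|\le1.2\}$ and their mutual distances are at least $e^{-\delta n/3}\gg\lambda_*^{-1/2}$.

On $\Gamma_0$ we have $\psi=-2\ln2$, and $-2\ln 2\le\psi\le0$ everywhere. By conformal invariance the Dirichlet integral of $\psi$ over the plane is $16\pi k_0(2\ln2-1)$. The cut-off increases it by at most $C$. Hence
\begin{multline}\label{u1}
\frac{\|u_p\|^2}{16\pi}+(m+\e)\int u_p\le\sum_i\big(2\ln\lambda_i+4\pi H(a_i,a_i)-1+U_{\sigma_P}(a_i)\big)\\
+\sum_{i<l}\G(a_i,a_l)+\tfrac12\la\sigma_P,\sigma_P\ra-k_0+C .
\end{multline}
The integral $x_i$ of $Ke^{u_p}$ over the disc of radius $\lambda_*^{-1/2}$ about $a_i$ satisfies
\begin{equation}\label{u2}
\ln x_i=\ln\big(\pi\lambda_i^2K(a_i)\big)+8\pi H(a_i,a_i)+\sum_{l\ne i}\G(a_i,a_l)+U_{\sigma_P}(a_i)+o(1/m).
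\end{equation}
Near $\Gamma_0$,
$$Ke^{u_p}dV_g=\frac{(1+o(1))\,e^V\,dA(\zeta)}{(|P|^2+|P^*|^2)^2},\qquad V=\ln(Kr_0^2)+\sum_i\varphi_{a_i,\lambda_i}+\int\mathsf R(\cdot,\zeta')\,d\sigma_P(\zeta').$$
The function $V$ differs from $Q_0$ by $O(\ln m)$ in $C^2$. We have $\|v_0\|_{C^2}+|\alpha_0-k_0/2|\le C\sqrt M$, so Lemma \ref{A1} applies. Let $x_0$ be the integral of $Ke^{u_p}$ over the annulus of that lemma. By \eqref{reg}, $\frac12\la\sigma_P,\sigma_P\ra=-2\int\ln|P|\,d\sigma_P+\frac12\iint\mathsf R\,d\sigma_Pd\sigma_P$. By \eqref{reg} and interlacing,
$$\avg_\xi\F(\nu_\xi)=-2\avg_\xi\sum_{\zeta\ne\zeta'\in\nu_\xi}\ln|\zeta-\zeta'|+\tfrac12\iint\mathsf R\,d\sigma_Pd\sigma_P+\int\ln(Kr_0^2)\,d\sigma_P+o(n).$$
Therefore \eqref{B2} becomes
\begin{equation}\label{u3}
k_0\ln\frac{x_0}{\pi k_0}\ge\tfrac12\la\sigma_P,\sigma_P\ra+\sum_iU_{\sigma_P}(a_i)+\avg_\xi\F(\nu_\xi)-o(n).
\end{equation}
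Also, \eqref{B1} and Jensen's inequality give $\Lambda\ge\ln x_0\ge\bar Q_0(1)-C\ln m\ge T-o(n)$.

Put $\rho_i=mx_ie^{-\Lambda}$ and $\rho_0=mx_0e^{-\Lambda}/k_0$, so that $k_0\rho_0+\sum_i\rho_i\le m$. Then
$$\mathcal E:=m(\Lambda-\ln m)-\sum_i\ln x_i-k_0\ln\frac{x_0}{k_0}\ge k_0(\rho_0-1-\ln\rho_0)+\sum_i(\rho_i-1-\ln\rho_i),$$
and every term on the right is nonnegative. Combining \eqref{u1}--\eqref{u3}, we get
$$I(u_p)\le-\avg_\xi\F(A_\xi)-\e\Lambda-\mathcal E+o(n)\le-E(k)-\e T-\Theta(p)-\mathcal E+o(n).$$
If some $\lambda_i<2\lambda_*$, then Proposition \ref{weak}(iii) and \eqref{u2} give
$$\mathcal E\ge\Lambda-\ln x_i-C\ln m\ge T/3-n/5-\delta n-o(n)\ge\delta n .$$
Both inequalities follow.

On $\mathcal C_k$ the number $\Lambda$ is bounded. By \eqref{u2} the $\lambda_i$ are bounded. By \eqref{B1} the zeros of $P$ stay away from $\Gamma_0$. Proposition \ref{weak} keeps the other parameters away from collisions and from the boundary of $W_k$. So $\mathcal C_k$ is compact.
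\end{proof}

\section{A lower bound for the functional under constraints}

Let $\eta=\e^{20}e^{-\sqrt m}$, so that $\e\ln(1/\eta)\le C\sqrt m$. For $u\in H^1(\Sigma)$ put $\mu_u=(m+\e)Ke^udV_g/\int Ke^udV_g$. Let $k\in\mathcal K$ and $y\in Y_k$. Let $z_i$ be the coordinate centered at the point $Z_i$ of $Z_k(y)$, chosen continuously on the ball $Y_k$, and let $B_i(x)=\{|z_i-x|<\eta\}$. We define
$$\mathsf M_i=\max_{|x|\le\sqrt\eta}\mu_u(B_i(x)),\qquad\mathsf b_i=\int_{|x|\le\sqrt\eta}\big(\mu_u(B_i(x))-\e\big)_+\,x\,dA(x),$$
and the continuous map
$$\Phi_k(u,y)=(\mathsf M_i-1,\ \mathsf b_i)_{1\le i\le m}\in\R^{3m}.$$
Suppose that $\mathsf M_i=1$ for all $i$, and let $B_i(o_i)$ be discs of mass one. They are disjoint and their complement has mass $\e$. So a disc $B_i(x)$ of mass larger than $\e$ meets $B_i(o_i)$. Consequently
\begin{equation}\label{bar}
\mathsf b_i\text{ is a positive multiple of a point within distance $2\eta$ of }o_i .
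\end{equation}

\begin{pro}\label{lower}
If $\Phi_k(u,y)=0$, then $I(u)\ge-E(k)-\e T+\frac13|y|^2-o(n)$.
\end{pro}

\begin{proof}
Write $\mu$ for $\mu_u$ and for its density. We have $\|u\|^2/16\pi-\int u\,d\mu\ge-\frac12\la\mu,\mu\ra$ when $u$ has mean zero. Hence
$$I(u)\ge\int\mu\ln\frac\mu K\,dV_g-\tfrac12\la\mu,\mu\ra+m(1+\ln\pi).$$
By \eqref{bar}, $|o_i|\le2\eta$. So every disc of radius $\eta$ in the chart $z_i$, near $Z_i$, has mass at most one.

Let $\mu_i$ be the restriction of $\mu$ to $B_i(o_i)$ and $\nu=\mu-\sum\mu_i$. For $\rho\in[\sqrt\eta,2\sqrt\eta]$ let $\nu_i$ be the restriction of $\nu$ to $\{|z_i|<\rho\}$ and $\nu_\infty=\nu-\sum\nu_i$. Their masses $s_i$ and $s_\infty$ add up to $\e$. Two points at distance $d$ are separated by one of these circles for a proportion at most $Cd/\sqrt\eta$ of the radii $\rho$. So we can choose $\rho$ such that the sum of the interactions between different pieces of $\nu$ is at most $C\e\ln(1/\eta)$.

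Lemma \ref{A2} shows that the entropy minus the self-energy of $\mu_i+\nu_i$ is at least
$$-1-\ln\pi-\phi(Z_i)+s_i\ln s_i-Cs_i\ln(1/\eta)-C\sqrt\eta .$$
Since $s_\infty<1$, the same quantity for $\nu_\infty$ is at least $-C$, by the dual form of the Moser--Trudinger inequality. Also $\sum s_i\ln s_i\ge-C\ln m$.

It remains to bound the interactions of the $\mu_i$ with the rest. By Proposition \ref{Z}(b), $\sum_{i<l}\la\mu_i,\mu_l\ra=\sum_{i<l}\G(Z_i,Z_l)+o(1)$. By Proposition \ref{Z}(b),(d) and $\max w=T+o(n)$,
$$\sum_i\la\mu_i,\nu-\nu_i\ra\le\e\big(T+o(n)+C\ln(1/\eta)\big).$$
Altogether $I(u)\ge-\F(Z_k(y))-\e T-o(n)$. We conclude with Proposition \ref{Z}(c).
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{t2}]
We have $|E(k)|\le m^2$ and $\sum k_j\le m$. So there are a number $E_*$ and a subset $\mathcal K'\subset\mathcal K$ with at least $\exp(m^{0.094})$ elements, on which $|E(k)-E_*|\le1$ and $\sum k_j$ is constant. Let $q=3m-\dim Y_k$ for $k\in\mathcal K'$. For $\theta\in[\delta n/8,\delta n/4]$ put
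$$X^\pm=\{u\in\mathring H^1:I(u)<-E_*-\e T\pm\theta\}.$$
All homology has coefficients in $\Z_2$.

By Proposition \ref{upper}, $p\mapsto u_p-\int u_p$ maps $(\mathcal O_k,\mathcal O_k\setminus\mathcal C_k)$ to $(X^+,X^-)$. The fundamental class of the manifold $\mathcal O_k$ along the compact set $\mathcal C_k$ thus gives a class $\mathsf c_k\in H_q(X^+,X^-)$.

By Proposition \ref{lower}, $\Phi_{k'}$ has no zero on $X^-\times Y_{k'}$ or on $X^+\times\partial Y_{k'}$. So it defines a linear form
$$H_q(X^+,X^-)\ni\mathsf c\longmapsto(\Phi_{k'})_*(\mathsf c\times[Y_{k'}])\in H_{3m}(\R^{3m},\R^{3m}\setminus0)=\Z_2 .$$
Its value on $\mathsf c_k$ is the mod $2$ degree of $\Psi(p,y)=\Phi_{k'}(u_p,y)$ on $\mathcal O_k\times{\rm int}\,Y_{k'}$. We show that this degree is $0$ for $k\ne k'$ and $1$ for $k=k'$. The classes $\mathsf c_k$ are then linearly independent, which proves the theorem.

\medskip\noindent{\bf Step 1: location of the zeros.}
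Attach to $p$ a set of $m$ \emph{nodes} $(a_i,\ell_i)$. For a bubble, $a_i$ is its center and $\ell_i=1/\lambda_i$. For a zero of $P$, $a_i$ is its radial projection to $\Gamma_0$ and $\ell_i$ is its distance to $\Gamma_0$ in the coordinate $z_{c_0}$. Since $|f'(\zeta)|\le\sum2/|1-\bar\zeta'\zeta|$ in the unit disc, the sum being over the zeros $\zeta'$ of $P$, we have
$$|\nabla u_p(x)|\le\frac{Cm}{\min_i\,(d_g(x,a_i)+\ell_i)} .$$
If this minimum exceeds $m^3\eta$, then $u_p$ has bounded oscillation on the disc of radius $m^2\eta$ about $x$. The disc of radius $\eta$ about $x$ then has mass at most $Cm^{-3}$. So every disc of radius $\eta$ and mass one has a node within $m^3\eta$ of its center, with $\ell_i\le m^3\eta$. At a zero of $\Psi$ there are $m$ such discs, far apart on this scale. Hence the nodes can be numbered so that
\begin{equation}\label{near}
d_g(a_i,Z_i)+\ell_i\le Cm^3\eta\qquad(1\le i\le m),
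\end{equation}
where $(Z_i)=Z_{k'}(y)$.

Assume \eqref{near}. The $a_i$ form an element $A$ of $W_k$, and
$$\F(A)=\F(Z_{k'}(y))+o(1)\le E(k)+o(n).$$
By Propositions \ref{weak}(i) and \ref{Z}(d), the profiles of the two systems differ by $o(n)$ uniformly. The circles of a system are the ridges of its profile. So the circles of the two systems correspond one to one, at distance $o(R)$. Counting the points in the cores, with Proposition \ref{Z}(a), shows that $k$ and $k'$ agree up to a permutation. Therefore $k=k'$, and $\Psi$ has no zero if $k\ne k'$.

Let $k=k'$. A circle $\{|z_c|=r\}$ at distance $o(R)$ from $\Gamma_j$ is a graph $\ln|\zeta_j|=F_{c,r}(\theta)$. Consider the map sending $(c,r)$ to the three discrete Fourier coefficients of order $0,\pm1$ of $(F_{c,r}(\theta_{jl}))_l$. After rescaling by $R$ it is $C^1$-close to an invertible linear map, as one sees from Euclidean circles. These three coefficients of $y^j$ vanish. So \eqref{near} forces $|y|\le1$. Moreover the ring components of the equations $z_i(a_i)=0$ have a single, non degenerate solution: $y=0$, and the circles and their points are those of $Z_k(0)$. The remaining components then determine the free points. Thus
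\begin{equation}\label{pos}
\text{the system $z_i(a_i)=0$, $1\le i\le m$, has one solution, of local degree }1\bmod2 .
\end{equation}

\medskip\noindent{\bf Step 2: the masses.}
Let $\mathcal R\subset\mathcal O_k\times{\rm int}\,Y_k$ be the open set where the nodes can be numbered so that $d_g(a_i,Z_i)+\ell_i<\sqrt\eta/2$. On the disc of radius $\eta^{1/8}$ about $Z_i$ we have
$$Ke^{u_p}=\big(1+O(\eta^{1/10})\big)\frac{g_i}{(\ell_i^2+|z_i-z_i(a_i)|^2)^2}.$$
Here $g_i=K(Z_i)\exp\big(8\pi H(Z_i,Z_i)+\sum_{l\ne i}\G(Z_i,Z_l)\big)$ for a bubble, and $g_i$ is one quarter of this for a zero of $P$. The second case follows from $|\zeta-\zeta'|^2+|1-\bar\zeta'\zeta|^2=2(|\zeta-1|^2+s^2)(1+O(s))$ for $\zeta'=1-s$. Outside these discs $U_{Z_k(y)}$ is subharmonic, so $Ke^{u_p}\le C\eta^{-1/2}\max g_i$ there. Put $x_i=g_i/\ell_i^2$, $X=\sum x_i$ and $\bar g_i=g_i/\eta^2$. Then $e^\Lambda=(1+O(\eta^{1/10}))\pi X$ and
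\begin{equation}\label{mass}
\mathsf M_i=\big(1+O(\eta^{1/10})\big)\mathsf M_i^0,\qquad\mathsf M_i^0=\frac{m+\e}X\,\frac{x_i^2}{x_i+\bar g_i}.
\end{equation}
Suppose that $\mathsf M_i^0=1+O(\eta^{1/10})$ for all $i$, and let $\bar g=\max\bar g_i$. Summing over $i$ and using $\eta^{1/10}\ll\e/m$, we get $X\le Cm^2\bar g/\e$. The individual equations give $x_i\ge X/2m$ and $X\ge\bar g/2m$. Hence
\begin{equation}\label{scale}
\bar g/(Cm^2)\le x_i\le Cm^2\bar g/\e .
\end{equation}
By Proposition \ref{Z}(b),(d), $\ln\max g_i=T+o(n)$, while $\ln g_i\le\frac23T+o(n)$ for the bubbles. So \eqref{scale} implies
$$\ell_i\le Cm\eta,\qquad\e(\Lambda-T)_+=o(n),\qquad\lambda_i^2\ge e^{T/3-o(n)}>4\lambda_*^2\ \text{ for the bubbles}.$$
Away from the discs of radius $\eta^{1/8}$, $f$ is close to a constant $\xi_0$ on $\Gamma_0$. So the fibre $\nu_{-\xi_0}$ has one point in each of the discs which meet $\Gamma_0$, and $\F(A_{-\xi_0})\le E(k)+o(n)$. We conclude that \eqref{near} and \eqref{scale} imply $\Theta=o(n)$ and confine $(p,y)$ to a compact subset of $\mathcal R$.

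\medskip\noindent{\bf Step 3: the degree.}
All zeros of $\Psi$ lie in $\mathcal R$. On $\mathcal R$ deform first $\mathsf b_i$ linearly into $z_i(a_i)$. By \eqref{bar} and Step 1, the zeros satisfy \eqref{near} during this homotopy, and by \eqref{mass} they satisfy \eqref{scale}. Next deform $\mathsf M_i$ linearly into $\mathsf M_i^0$. The zeros now have $a_i=Z_i$ and again satisfy \eqref{scale}. So they stay in a compact subset of $\mathcal R$, and the degree does not change.

The final system is triangular. Its position part is \eqref{pos}. With $s=X/(m+\e)$, the equations $\mathsf M_i^0=1$ read
$$\frac{x_i}s=\frac12\Big(1+\sqrt{1+4\bar g_i/s}\Big),\qquad\sum_i\frac{x_i}s=m+\e .$$
The sum of the right sides decreases from $+\infty$ to $m$ as $s$ increases, with negative derivative. So there is exactly one solution, and it is non degenerate. It lies in $\mathcal R$ by Step 2. The degree is $1$.
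\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Let first $8\pi m<\varrho<8\pi(m+1)$. The solutions form a compact set \cite{Li}, so they are finite in number. The Morse inequalities hold between any two regular values of $J_\varrho$. This follows from Lucia's deformation lemma \cite{Lu,Ma,DeM}, and also from the Palais--Smale condition proved in \cite{MMM}. By Theorem \ref{t2} there are at least $\exp(m^{0.094})\ge\exp\big((8\pi(m+1))^{1/11}\big)$ solutions of Morse index $q$.

Now let $\varrho=8\pi(m+1)$. We use the following consequence of \cite[Theorem 1.1]{CL1}: if $\Delta_g\ln K+\varrho-2K_g>0$ on $\Sigma$, then any sequence of solutions which blows up with parameters $\varrho_l\to\varrho$ has $\varrho_l>\varrho$ for large $l$. The hypothesis holds for large $m$. So the solutions with parameter in $[\varrho-1,\varrho]$ form a compact set. Those with parameter $\varrho$ are non degenerate. By the implicit function theorem, for $\varrho'<\varrho$ close to $\varrho$ the solutions at $\varrho'$ are non degenerate and correspond one to one to those at $\varrho$, with the same Morse indices. The first case applies to $\varrho'$, because the threshold on $m$ does not depend on $\e$.
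\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
We work in the manifold of unordered configurations, on which $\F$ is proper and bounded below. Let $\mathcal K'$, $E_*$ and $\theta$ be as above, with $E_*\pm\theta$ regular values. By Proposition \ref{weak}, $\{A\in W_k:\F(A)<E(k)+\delta n\}$ is a manifold of dimension $2m-\dim Y_k$. It defines a mod $2$ homology class of the pair $(\{\F>E_*-\theta\},\{\F>E_*+\theta\})$. By Proposition \ref{Z}(c), $\F<E_*+\theta$ on $Z_{k'}(Y_{k'})$ and $\F<E_*-\theta$ on $Z_{k'}(\partial Y_{k'})$. So the intersection number with $Z_{k'}$ is a linear form on the homology of this pair. By the argument of Step 1, its value on the class of $W_k$ is $1$ if $k=k'$ and $0$ otherwise. The Morse inequalities for $-\F$ give the result.
\end{proof}

\section{Appendix}

In the first lemma $P$ is a monic polynomial of degree $k\in[n,4n]$ with zeros in the open unit disc, and $P^*,f,\nu_\xi,\sigma_P$ are as in Section 5.

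\begin{lem}\label{A1}
Let $V$ be defined on $\Omega=\{|\ln|\zeta||<k^{-1}\ln m\}$. Suppose that $V(\zeta)=V(\zeta/|\zeta|)+2k\ln|\zeta|+o(1)$, and that the first two derivatives of $\theta\mapsto V(e^{i\theta})$ are $o(k/\ln m)$. Then
\begin{equation}\label{B1}
x_0:=\int_\Omega\frac{e^V\,dA}{(|P|^2+|P^*|^2)^2}\ge(1-o(1))\frac\pi kS^2,\qquad S=\frac1{2\pi}\int_{|\zeta|=1}\frac{e^{V/2}}{|P|^2}\,d\theta,
\end{equation}
uniformly in $P$. Consequently
\begin{equation}\label{B2}
k\ln\frac{x_0}{\pi k}\ge\int V\,d\sigma_P-2\int\ln|P|\,d\sigma_P-2\avg_\xi\sum_{\zeta\ne\zeta'\in\nu_\xi}\ln|\zeta-\zeta'|-o(k),
\end{equation}
where the sum is over ordered pairs.
\end{lem}

\begin{proof}
Let $v(\zeta)=\frac12V(\zeta/|\zeta|)$ and $B=\zeta^{k-1}e^v/(P^*)^2$. Let $\Omega^-$ be the part of $\Omega$ in the unit disc. By inversion in the unit circle,
$$x_0=(2+o(1))\int_{\Omega^-}\frac{|B|^2}{(1+|f|^2)^2}\,dA .$$
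The harmonic extension $\tilde v$ of $v$ from the circle satisfies $\tilde v=v+o(1)$ on $\Omega^-$, and $e^{\tilde v}|P^*|^{-2}$ is subharmonic in the disc. So the mean of $|B|$ on a circle $|\zeta|=s$ in $\overline{\Omega^-}$ is at most $(1+o(1))s^{k-1}S$. Integrate over $\Omega^-$ the identity
$$\partial_\zeta\Big(\frac{f\bar B}{1+|f|^2}\Big)=\frac{f'\bar B}{(1+|f|^2)^2}+\frac{f\bar B\,\partial_\zeta v}{1+|f|^2}.$$
On the unit circle $f\bar B=\zeta e^v/|P|^2$, so this circle contributes $\pi S/2$ to the boundary integral. The inner circle and the last term contribute $o(S)$. Hence
$$\int_{\Omega^-}\frac{f'\bar B}{(1+|f|^2)^2}\,dA=\Big(\frac\pi2+o(1)\Big)S .$$
Since $f$ has degree $k$, $\int_{|\zeta|<1}|f'|^2(1+|f|^2)^{-2}dA=k\pi/2$. The Cauchy--Schwarz inequality gives \eqref{B1}.

Jensen's inequality for the probability $\sigma_P/k$ gives
$$k\ln(S/k)\ge\int\big(V/2-2\ln|P|-\ln|f'|\big)\,d\sigma_P .$$
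The polynomial $P-\xi P^*$ has the zeros $\nu_\xi$ and the leading coefficient $1-\xi\overline{P(0)}$. So for $\zeta\in\nu_\xi$,
$$|P(\zeta)||f'(\zeta)|=|1-\xi\overline{P(0)}|\prod_{\zeta'\in\nu_\xi\setminus\zeta}|\zeta-\zeta'| .$$
The average of $\ln|1-\xi\overline{P(0)}|$ over $\xi$ is zero, and \eqref{B2} follows.
\end{proof}

For a bounded or finite entropy density $F\ge0$ in the plane, supported in a set of diameter at most one, put
$$\mathcal G(F)=\int F\ln F+2\iint F(x)F(x')\ln|x-x'|\,dx\,dx' .$$
The sharp logarithmic Hardy--Littlewood--Sobolev inequality \cite{Be,CaL} states that $\mathcal G(F)\ge-1-\ln\pi$ if $\int F=1$.

\begin{lem}\label{A2}
Let $\eta\le1/2$. Suppose that $\int F=1+s\le2$ and that the largest mass of a disc of radius $\eta$ is exactly one. Then
$$\mathcal G(F)\ge-1-\ln\pi+s\ln s-Cs\ln(1/\eta).$$
\end{lem}

\begin{proof}
The logarithmic kernel is nonpositive on the support. So the sharp inequality gives $\mathcal G\ge\rho\ln\rho-C\rho$ for a density of mass $\rho\le1$.

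Next consider a density of mass at most $2$ for which every disc of radius $\eta/4$ has mass at most one. Cut it by a square grid of mesh $\eta/4$ and apply the last bound on each square. A random translate of the grid separates $x$ from $x'$ with probability at most $C|x-x'|/\eta$. So for some translate the terms between different squares are at least $-C\ln(1/\eta)$. For such a density we obtain
\begin{equation}\label{rough}
\mathcal G\ge-C\ln(1/\eta).
\end{equation}
This proves the lemma if $s\ge0.1$.

Let $0<s<0.1$. If some disc of radius $\eta/2$ has mass larger than $0.9$, take a concentric disc of mass one and radius at least $\eta$. Otherwise take any disc of mass one. Let $F_1$ be the restriction of $F$ to the chosen disc, and write $F=F_1+\theta F_2$ with $\theta=10s$, so that $F_2$ has mass $0.1$. In both cases a disc of radius $\eta/4$ to which $F_2$ gives positive mass has $F_1$-mass at most $0.9$. So \eqref{rough} applies to $F_1+F_2$. The densities $F_1$ and $F_2$ live on disjoint sets and $\theta^2\le\theta$. Therefore
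$$\mathcal G(F)\ge(1-\theta)\mathcal G(F_1)+\theta\,\mathcal G(F_1+F_2)+s\ln\theta,$$
and the lemma follows.
\end{proof}

\end{document}
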